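# Hurwitz numbers for reflection groups are graded characters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach to every finite complex reflection group $W$ a finite-dimensional graded representation whose character counts the connected reflection factorizations of every element of $W$ in every genus. The construction and the proof are case-free, and for real groups the representation has the hard Lefschetz property. We also answer the positivity question of Douvropoulos, Lewis and Morales for full factorizations in Weyl groups.

## 1. Introduction

In 1891 Hurwitz [Hur] turned the enumeration of branched covers of the sphere into a problem about permutations. For a permutation in $\mathfrak S_n$ of cycle type $\lambda=(\lambda_1,\dots,\lambda_r)$, the *genus-$\gamma$ Hurwitz number* $H_\gamma(\lambda)$ counts its factorizations into $n+r+2\gamma-2$ transpositions that generate a transitive group. In genus $0$ he found a product formula.

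**Theorem 1.1 (Hurwitz formula).** *We have*
$$H_0(\lambda)=(n+r-2)!\cdot n^{r-3}\cdot\prod_{i=1}^r\frac{\lambda_i^{\lambda_i}}{(\lambda_i-1)!}.$$

In higher genus, product formulas give way to structural statements. The best known is the ELSV formula [ELSV], which expresses $H_\gamma(\lambda)$ as an integral over a moduli space of curves.

The same counting problem makes sense in a complex reflection group $W$, with reflections in place of transpositions. Chapuy and Stump [CS] solved it in all genera for Coxeter elements; see also [Mic, Dou]. The infinite family $G(m,p,n)$ can be reduced to the symmetric group [PR, DLM1, FGK]. Douvropoulos, Lewis and Morales [DLM3] extended Theorem 1.1 to parabolic quasi-Coxeter elements of well generated groups, by a case-by-case argument.

Those authors then asked what structure underlies the higher genus numbers [DLM3, §§4.4, 4.6]. For the identity of a Weyl group these numbers are encoded by one polynomial, and they asked whether its coefficients are nonnegative and count something [DLM3, Question 4.3]. They report an unpublished result of Douvropoulos, Chapuy and Louf that for $\mathfrak S_n$ it is the $h$-polynomial of a transportation polytope. For other groups no interpretation was conjectured.

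In this paper we show that the Hurwitz numbers of any complex reflection group, for all elements and all genera at once, are governed by a single finite-dimensional representation.

Let $W$ act on $V=\mathbb C^n$ with no nonzero fixed vector, and let $\mathcal R$ be its set of reflections. Transitivity has two natural analogues. A factorization $g=t_1\cdots t_k$ with $t_i\in\mathcal R$ is *full* if the $t_i$ generate $W$. We call it *connected* if the $t_i$ lie in no common proper parabolic subgroup, that is, if they fix no common nonzero vector. In $\mathfrak S_n$ both conditions mean transitivity. We write
$$\mathcal F^{\mathrm{conn}}_W(g;z):=\sum_{k\ge0}\#\{\text{connected factorizations }g=t_1\cdots t_k\}\cdot\frac{z^k}{k!},$$
and we define $\mathcal F^{\mathrm{full}}_W(g;z)$ and $\mathcal F_W(g;z)$ in the same way from full and from arbitrary factorizations.

### 1.1. Main theorems

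**The complex case.** Our main result has no hypothesis on the group or on the element.

**Theorem 1.2 (main theorem).** *For every complex reflection group $W$ of rank $n$ there is a finite-dimensional graded $W$-module $\mathcal H_W=\bigoplus_{i\in\mathbb Z}\mathcal H_W^i$, constructed in Definition 3.2, such that for every $g\in W$,*
$$\mathcal F^{\mathrm{conn}}_W(g;\log q)=\frac{(q-1)^n\det_V(q-g)}{q^n\cdot\#W}\cdot\sum_i\operatorname{tr}\bigl(g\mid\mathcal H^i_W\bigr)\,q^i. \tag{1.1}$$

We call $\mathcal H_W$ the *Hurwitz module*. It is built from rational functions on $V$ with poles on the reflecting hyperplanes, and its definition involves neither factorizations nor characters. The theorem implies that for every character $\psi$ of $W$,
$$\sum_{g\in W}\frac{\overline{\psi(g)}\,\mathcal F^{\mathrm{conn}}_W(g;\log q)}{(q-1)^n\det(q-g)}\in\mathbb N[q,q^{-1}].$$
This statement has the shape of the Ooguri–Vafa integrality conjecture for open string amplitudes [OV], strengthened by positivity.

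Full factorizations are recovered by inversion. Let $\mu$ be the Möbius function of the poset of reflection subgroups of $W$.

**Corollary 1.3.** *Formula (1.1) holds for $\mathcal F^{\mathrm{full}}_W$ if $\mathcal H_W$ is replaced by the virtual module $\sum_{W'}\mu(W',W)\operatorname{Ind}_{W'}^W\mathcal H_{W'}$, where $W'$ runs over the reflection subgroups of rank $n$. In particular, the Laurent polynomial $\mathcal F^{\mathrm{full}}_W(g;\log q)$ is divisible by $(q-1)^n\det(q-g)$ for every $g\in W$.*

The signs here cannot be removed in general (see §4.2). Connectedness is therefore the version of transitivity for which positivity holds uniformly.

**The real case.** For real groups the Hurwitz module has further symmetry.

**Theorem 1.4 (hard Lefschetz).** *If $W$ is real, then $\mathfrak{sl}_2$ acts on $\mathcal H_W$, commuting with $W$, and $\mathcal H^i_W$ is the weight space of weight $i$. Moreover there is a $W$-stable refinement*
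$$\mathcal H^i_W=\bigoplus_{a,b\ge0,\ a-b=i}\mathcal H_W^{a,b}\qquad\text{with}\qquad\mathcal H_W^{a,b}\cong\mathcal H_W^{b,a}.$$

Thus the multiplicities of each irreducible representation in the $\mathcal H_W^i$ are symmetric in $i$, and unimodal along each parity. The bigrading gives a symmetric $q,t$-refinement of the Hurwitz numbers of every finite Coxeter group.

**The Weyl group case.** For a Weyl group of rank $n$, put
$$\Psi_W(q):=\frac{\#W\cdot\mathcal F^{\mathrm{full}}_W(\mathrm{id};\log q)}{(q-2+q^{-1})^n}.$$
The polynomial in [DLM3, Question 4.3] is $\Phi_W(\mathrm{id};q)=q^{\#\mathcal R-n}\Psi_W(q)$.

Write $[h]:=q^{(h-1)/2}+q^{(h-3)/2}+\dots+q^{-(h-1)/2}$. A *doubly increasing tree* is a rooted tree on $\{1,\dots,n\}$ whose labels increase away from the root, together with a second labeling by $1,\dots,n$ with the same property. Let $\mathcal T_n$ be the set of these. For a vertex $v$, let $h_v$ be the size of the subtree rooted at $v$.

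**Theorem 1.5 (positivity for Weyl groups).** *For every Weyl group $W$ we have $\Phi_W(\mathrm{id};q)\in\mathbb N[q]$. In the classical types, for $n\ge2$,*
$$\Psi_{\mathfrak S_n}=\sum_{T\in\mathcal T_n}\prod_{v=2}^n[h_v]^2,\qquad\qquad\Psi_{B_n}=[n]^2\sum_{T\in\mathcal T_n}\prod_{v=2}^n[2h_v]^2,$$
$$\Psi_{D_n}=\sum_{T\in\mathcal T_n}\sum_{v=2}^n[h_v]^4\prod_{1<u<v}[2h_u]^2\prod_{v<u\le n}4[h_u]^2.$$

Expanding the $q$-integers exhibits each of these as the generating function of a statistic on decorated trees. Unlike Theorems 1.2 and 1.4, this theorem is proved type by type. For the five exceptional Weyl groups it relies on the computation reported in [DLM3, §4.4], and we give no statistic in those types.

### 1.2. The original Hurwitz formula as a character formula

Take $W=\mathfrak S_n$, which has rank $n-1$, and let $g$ have cycle type $\lambda$. Then $\det(q-g)=(q-1)^{-1}\prod_i(q^{\lambda_i}-1)$. Comparing lowest terms at $q=1$ in (1.1) shows that Theorem 1.1 is equivalent to
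$$\operatorname{tr}(g\mid\mathcal H_{\mathfrak S_n})=\binom{n}{\lambda_1,\dots,\lambda_r}\cdot n^{r-3}\cdot\prod_{i=1}^r\lambda_i^{\lambda_i}.$$
So genus $0$ sees the ungraded character of the Hurwitz module, and the grading carries the higher genera. For $n=3$, the spaces $\mathcal H^{\pm1}$ are trivial representations, and $\mathcal H^0$ is the sum of $V$ and two trivial representations.

In the same way, the main theorem of [DLM3], summed over the reflection subgroups of rank $n$, becomes a dimension formula:
$$\dim\mathcal H_W=\#W\cdot\sum_B\frac1{\operatorname{GD}(B)}.$$
Here $B$ runs over the sets of $n$ reflections with linearly independent roots, and $\operatorname{GD}(B)$ is the determinant of the pairing between their roots and coroots.

### 1.3. Overview of the paper

Section 2 collects background, including a theorem of Berest and Chalykh that is the main outside input. In Section 3 we construct the Hurwitz module and prove the results above. In Section 4 we show that the polytope interpretation has no analogue in type $E$, and we pose two questions.

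## 2. Preliminaries and background

### 2.1. Complex reflection groups and their flats

We refer to [LT] for the facts in this subsection. Fix a $W$-invariant Hermitian form on $V$. For each reflecting hyperplane $H$, choose a linear form $\alpha_H$ with kernel $H$, and let $e_H$ be the order of the pointwise stabilizer of $H$. For $t\in\mathcal R$ with fixed space $V^t=H$, put $\alpha_t:=\alpha_H$ and $e_t:=e_H$. Define $\rho_t\in V$ by $v-tv=\alpha_t(v)\rho_t$.

A *flat* is an intersection of reflecting hyperplanes; both $V$ and $0$ are flats. The pointwise stabilizer $W_X$ of a flat $X$ is a *parabolic subgroup*. By Steinberg's theorem it is generated by $\mathcal R_X:=\mathcal R\cap W_X$. It acts on $X^\perp$ with no nonzero fixed vector, and its flats there are the spaces $Y\cap X^\perp$ for flats $Y\supseteq X$.

The polynomial $J_X:=\prod_{t\in\mathcal R_X}\alpha_t$ satisfies $J_X(wx)=\det(w)^{-1}J_X(x)$ for $w\in W_X$. The discriminant $\prod_{H\supseteq X}\alpha_H^{e_H}$ is $W_X$-invariant. For flats $X\subseteq Y$, the quotient of discriminants
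$$D_{X,Y}:=\prod_{H\supseteq X,\ H\not\supseteq Y}\alpha_H^{e_H}$$
is therefore $W_Y$-invariant.

### 2.2. Generating functions for factorizations

For an irreducible character $\chi$, let $c(\chi):=\sum_{t\in\mathcal R}\chi(t)/\chi(1)$. This is an algebraic integer. It is also rational, as one sees by summing over one hyperplane at a time, so $c(\chi)\in\mathbb Z$. The Frobenius formula reads
$$\mathcal F_W(g;\log q)=\frac1{\#W}\sum_\chi\chi(1)\chi(g^{-1})q^{c(\chi)}. \tag{2.1}$$

We extend the series attached to a subgroup by zero outside that subgroup. Sorting factorizations by their common fixed space, or by the group they generate, gives
$$\mathcal F_W=\sum_{X\text{ flat}}\mathcal F^{\mathrm{conn}}_{W_X},\qquad\qquad\mathcal F_W^{\mathrm{conn}}=\sum_{\operatorname{rank}W'=n}\mathcal F^{\mathrm{full}}_{W'}. \tag{2.2}$$
By induction, all these series are Laurent polynomials in $q=e^z$.

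We need a special case of Scott's inequality [Sco].

**Lemma 2.1.** *A connected factorization $t_1\cdots t_k=\mathrm{id}$ has length $k\ge2n$.*

*Proof.* Define $a:V\to\mathbb C^k$ by $a(v)_i=\alpha_{t_i}(t_{i+1}\cdots t_kv)$, and $b:\mathbb C^k\to V$ by $b(c)=\sum_ic_i\rho_{t_i}$. The composite $ba$ telescopes to $1-t_1\cdots t_k=0$. By connectedness, $a$ is injective and $b$ is surjective. ∎

For a graded $W$-module $E=\bigoplus_jE_j$, bounded below and with finite-dimensional pieces, we write
$$\operatorname{ch}_gE:=\sum_j\operatorname{tr}(g^{-1}\mid E_j)\,q^{-j}.$$
This is the graded character of the dual of $E$.

### 2.3. Quasi-invariants

Quasi-invariants were introduced by Chalykh and Veselov [CV]. For real groups their Hilbert series were found in [FV, BEG]. We use the version with values in the group algebra, due to Berest and Chalykh [BC].

Let $G=W_X$, acting on $V$. Define
$$\mathbf Q(G):=\bigl\{(f_w)_{w\in G}\in\mathbb C[V]^{\oplus G}:\ f_{tw}\equiv f_w \bmod\alpha_t^{e_t}\ \text{ for all }t\in\mathcal R_X,\ w\in G\bigr\}.$$
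The group acts by $(gf)_w(x)=f_{g^{-1}w}(g^{-1}x)$. For $\xi\in V$, the *Dunkl operator* is
$$T_\xi:=\partial_\xi-\sum_{t\in\mathcal R_X}\frac{\alpha_t(\xi)}{\alpha_t}\,(1-t).$$
These operators commute [DO], so $p(T)$ is defined for each $p$ in the symmetric algebra $S(V)$. Together with $\mathbb C[V]$ and $G$ they generate a rational Cherednik algebra. Its *standard module* $\mathbb C[V]\otimes\chi$ is induced from the irreducible representation $\chi$, on which the $T_\xi$ act by zero.

**Theorem 2.2 ([BC, §3.2 and §§7–8]).** *The space $\mathbf Q(G)$ is stable under $G$ and the Dunkl operators. As a module over the Cherednik algebra, it is the direct sum of $\chi(1)$ copies of the standard module $\mathbb C[V]\otimes\chi$ for each irreducible $\chi$.*

In the notation of [BC], the multiplicities are $k_{H,0}=0$ and $k_{H,i}=1$ for $i\neq0$. It is shown there that the quasi-invariants with values in an irreducible representation $\tau$ form the standard module of a representation $\tau'$, where $\tau\mapsto\tau'$ is a dimension-preserving permutation. Summing over the regular representation gives the statement above. The proof in [BC] is case-free.

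**Corollary 2.3.** *With the grading by polynomial degree,*
$$\operatorname{ch}_g\mathbf Q(W)=q^{-\#\mathcal R}\cdot\frac{\#W\cdot\mathcal F_W(g;\log q)}{\det(1-q^{-1}g)}.$$

*Proof.* Let $v_j$ be a basis of $V$, with coordinates $x_j$. The Euler vector field equals $\sum_jx_jT_{v_j}+\sum_{t\in\mathcal R}(1-t)$. Hence the generating copy of $\chi$ in a standard summand has degree $\#\mathcal R-c(\chi)$. Since $\operatorname{ch}_g\mathbb C[V]=1/\det(1-q^{-1}g)$, the claim follows from (2.1). ∎

## 3. Proof of the main results

We begin with the construction. Let $W$ act on tuples $(\phi_w)_{w\in W}$ of functions by permuting the entries: $(g\phi)_w=\phi_{g^{-1}w}$. A rational function *vanishes along* a hyperplane if it has positive order at the generic point of that hyperplane.

**Definition 3.1.** For a flat $X$, let $Q_X$ be the space of tuples $(\phi_w)_{w\in W}$ of rational functions on $V$ such that

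1. each $J_X\phi_w$ is a polynomial, and
2. for all $w\in W$ and $t\in\mathcal R_X$, the function $\phi_w(tx)-\det(t)\,\phi_{wt}(x)$ vanishes along $V^t$.

An element of $Q_X\otimes\mathbb C[V]$ is a tuple $\phi(x,y)$ of functions of two vectors, polynomial in $y$. Expand it around the diagonal:
$$\phi(y+u,y)=\sum_{d\ge0}\phi^{(d)}(y,u),$$
where $\phi^{(d)}$ is rational in $y$ and is a homogeneous polynomial of degree $d$ in $u$. For $\phi\ne0$, the least $d$ with $\phi^{(d)}\neq0$ is the *order* of $\phi$, and that $\phi^{(d)}$ is its *leading term*.

**Definition 3.2.** Let $M_X\subseteq\mathbb C(y)[u]^{\oplus W}$ be the span of the leading terms of the elements of $Q_X\otimes\mathbb C[V]$. It is a $W$-module, graded by total degree in $y$ and $u$. We show in Proposition 3.8 that $M_Y\subseteq M_X$ whenever $Y\supseteq X$. Put
$$P_X:=M_X\Big/\sum_{Y\supsetneq X}M_Y.$$
The *Hurwitz module* $\mathcal H_W$ is the graded dual of $P_0$, indexed so that $\mathcal H_W^i$ is dual to the part of $P_0$ of degree $-n-i$.

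**Example 3.3.** Let $W$ be the group of $e$th roots of unity, acting on $\mathbb C$, and put $\epsilon_j:=(w^j)_{w\in W}$. Then
$$Q_0=\bigoplus_{j=0}^{e-1}\epsilon_j\cdot\bigl(\mathbb Cx^{j+1-e}\oplus x\,\mathbb C[x]\bigr),\qquad M_0=\bigoplus_{j=0}^{e-1}\epsilon_j\cdot\bigl(y^{j+1-e}\mathbb C[y]+\mathbb C[y,u]\bigr).$$
Since $M_V=\mathbb C[y,u]^{\oplus W}$, the quotient $P_0$ has the basis $\epsilon_jy^{-1-i}$ with $i,j\geq0$ and $i+j\le e-2$. The graded trace of $g$ on $\mathcal H_W$ is $\sum_{i+j\le e-2}q^ig^j$. For $g\ne1$ this equals $(q^e-1)/((q-1)(q-g))$, in agreement with $\mathcal F_W^{\mathrm{conn}}(g;\log q)=(q^{e-1}-q^{-1})/e$.

**Example 3.4.** For the exceptional group $G_4$, equations (2.1) and (2.2) give
$$24\cdot\mathcal F^{\mathrm{conn}}_{G_4}(\mathrm{id};\log q)=q^8-24q^2+81-64q^{-1}+6q^{-4}.$$
By Theorem 1.2, the spaces $\mathcal H^6,\mathcal H^5,\dots,\mathcal H^{-2}$ have dimensions $1,4,10,20,35,56,60,24,6$.

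### Outline of the proof

The character of $Q_0$ counts all factorizations (§3.1). We want to lift the sum over flats in (2.2) to a filtration. The spaces $Q_X$ cannot provide one, since they are not nested, as Example 3.3 already shows. The main step is that their spaces of leading terms are nested (§3.3). We prove this with differential operators that come from the Dunkl operators and act on every $M_X$ by the same formula (§3.2). A localization argument then filters $M_0$ with quotients $P_X$ (§3.4), and Theorem 1.2 follows by taking characters (§3.5). Real groups and Weyl groups are treated in §§3.6 and 3.7.

### 3.1. First properties

The conditions defining $Q_X$ relate only entries indexed by the same coset $wW_X$, and they have the same form on every coset. On the coset $W_X$ itself, the substitution
$$\phi_w(x)=\frac{f_w(wx)}{J_X(x)} \tag{3.1}$$
identifies the solutions with $\mathbf Q(W_X)$.

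To check this, put $F_w(x):=f_w(wx)$. The congruence for the reflection $wtw^{-1}$ reads $F_{wt}(x)\equiv F_w(tx)\bmod\alpha_t^{e_t}$. This is condition (2), because $J_X(tx)=\det(t)^{-1}J_X(x)$ and $J_X$ has order $e_t-1$ along $V^t$. The identification is $W_X$-equivariant and lowers degrees by $\#\mathcal R_X$.

Each homogeneous piece of $Q_X\otimes\mathbb C[V]$ is finite-dimensional and is filtered by order. The associated graded space is the corresponding piece of $M_X$. Hence Corollary 2.3 gives
$$\operatorname{ch}_gM_0=\frac{\#W\cdot\mathcal F_W(g;\log q)}{(1-q^{-1})^n\det(1-q^{-1}g)}. \tag{3.2}$$

For a flat $X$, let $y_X$ and $u_X$ denote the components of $y$ and $u$ along $X$. A superscript $X$ indicates that a construction is applied to $W_X$ acting on $X^\perp$.

**Lemma 3.5.** *Let $X\subseteq Y$ be flats.*

*(a) We have $M_Y=\operatorname{Ind}_{W_X}^W\bigl(M^X_{Y\cap X^\perp}\bigr)\otimes\mathbb C[y_X,u_X]$.*

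*(b) We have $D_{X,Y}(y)\,M_Y\subseteq M_X$ and $D_{X,Y}(y)\,M_X\subseteq M_Y$.*

*Proof.* (a) The conditions defining $Q_Y$ split over the cosets of $W_X$. They can also be checked coefficient by coefficient in the coordinates along $X$. Thus
$$Q_Y=\operatorname{Ind}_{W_X}^W\bigl(Q^X_{Y\cap X^\perp}\bigr)\otimes\mathbb C[X].$$
After adjoining the variables $y$, choose in each of the two factors a homogeneous basis whose leading terms are linearly independent. The products of these basis elements again have linearly independent leading terms. So passing to leading terms commutes with the tensor product.

(b) Since $D_{X,Y}$ is $W_Y$-invariant, multiplication by $D_{X,Y}(x)$ preserves the conditions along the hyperplanes containing $Y$. Let $H$ be a hyperplane that contains $X$ but not $Y$, so that $D_{X,Y}$ has order $e_H$ along $H$. The entries of an element of $Q_X$ or $Q_Y$ have order at least $1-e_H$ along $H$. After multiplication they all vanish along $H$, which meets the requirements of both spaces there. Hence $D_{X,Y}(x)$ maps $Q_Y$ to $Q_X$ and $Q_X$ to $Q_Y$. On leading terms it acts as $D_{X,Y}(y)$. ∎

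### 3.2. Operators on leading terms

Fix a basis $v_1,\dots,v_n$ of $V$, and use it to give coordinates to $x$, $y$ and $u$. For $p\in S(V)=\mathbb C[v_1,\dots,v_n]$, write $p_j:=\partial p/\partial v_j$.

**Lemma 3.6.** *Let $p\in S(V)$ be $W$-invariant and homogeneous of degree $m\geq 2$. For every flat $X$, the space $Q_X$ is stable under an operator $p(\partial_x)+R_X$, where $R_X$ is a matrix of differential operators of order at most $m-2$ with rational coefficients.*

*Proof.* It suffices to treat the coset $W_X$. We transport the Dunkl operators through (3.1) and replace the summation variable $t$ by $wtw^{-1}$. The logarithmic derivative of $J_X$ cancels the terms coming from the $1$ in $1-t$, and we obtain
$$(T_\xi\phi)_w=\partial_{w^{-1}\xi}\,\phi_w+\sum_{t\in\mathcal R_X}\frac{\alpha_t(w^{-1}\xi)}{\alpha_t(x)}\,\phi_{wt^{-1}}.$$
Write this as $T_\xi=A+B$, where $A$ is diagonal with constant coefficients and $B$ has order zero. Modulo operators of order at most $m-2$,
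$$T_\xi^m\equiv A^m+\sum_{i+j=m-1}A^iBA^j.$$
Put $a:=w^{-1}\xi$. To the same accuracy, the $(w,wt^{-1})$ entry of the last sum is $1/\alpha_t(x)$ times the constant-coefficient operator given by
$$\alpha_t(a)\sum_{i+j=m-1}a^i(ta)^j=\frac{a^m-(ta)^m}{\rho_t}\in S(V).$$
The powers $\xi^m$ span the degree-$m$ part of $S(V)$. So for every homogeneous $p$ of degree $m$,
$$(p(T)\phi)_w\equiv(w^{-1}p)(\partial_x)\,\phi_w+\sum_{t\in\mathcal R_X}\frac1{\alpha_t(x)}\left(\frac{w^{-1}p-tw^{-1}p}{\rho_t}\right)(\partial_x)\,\phi_{wt^{-1}}.$$
When $p$ is invariant, the first term is $p(\partial_x)\phi_w$ and the sum vanishes. By Theorem 2.2, $p(T)$ is the required operator. ∎

The remainder $R_X$ depends on $X$, but it does not affect the leading terms that we need.

**Proposition 3.7.** *Every $M_X$ is stable under multiplication by $y_j$, under $\partial_{u_j}$, and under the operators*
$$L_p:=\sum_{j=1}^np_j(\partial_u)\,\partial_{y_j}$$
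*for all $p$ as in Lemma 3.6.*

*Proof.* The space $Q_X\otimes\mathbb C[V]$ is stable under $y_j$, which gives the first claim. It is also stable under $-\partial/\partial y_j$, taken at fixed $x$. In the coordinates $(y,u)$ this operator is $\partial_{u_j}-\partial_{y_j}$, while $\partial/\partial x_j$ becomes $\partial_{u_j}$.

Let $\phi$ have order $d$. Then $(\partial_{u_j}-\partial_{y_j})\phi$ has no terms of $u$-degree below $d-1$, and its term of degree $d-1$ is $\partial_{u_j}\phi^{(d)}$. This proves the second claim.

By Lemma 3.6, the space $Q_X\otimes\mathbb C[V]$ is stable under
$$p(\partial_u)+R_X-p(\partial_u-\partial_y).$$
By Taylor's formula, this operator is $L_p$ plus terms with at most $m-2$ derivatives in $u$, whose coefficients are power series in $u$ over $\mathbb C(y)$. Applied to $\phi$, it gives an element with no terms of $u$-degree below $d-m+1$. The term of degree $d-m+1$ is $L_p\phi^{(d)}$. ∎

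### 3.3. The leading terms are nested

The commutator argument below adapts a device of Berest [Ber], used to construct Baker–Akhiezer functions in [CFV].

**Proposition 3.8.** *If $X\subseteq Y$ are flats, then $M_Y\subseteq M_X$.*

*Proof.* By Lemma 3.5(a) we may assume that $X=0$ and $Y\ne0$. Put $D:=D_{0,Y}$ and
$$\mathfrak a:=\{a\in\mathbb C[y,\partial_u]:\ aM_Y\subseteq M_0\}.$$
We will find an element of $\mathfrak a$ that maps $M_Y$ onto itself.

*Step 1: elements of $\mathfrak a$ with constant coefficients.* By Lemma 3.5(b), we have $D(y)\in\mathfrak a$. The operator $L_p$ preserves both $M_Y$ and $M_0$, so $\mathfrak a$ is stable under
$$a\longmapsto L_pa-aL_p=\sum_jp_j(\partial_u)\frac{\partial a}{\partial y_j}.$$
Applying this map $\deg D$ times to the homogeneous polynomial $D(y)$ gives $(\deg D)!\cdot\pi(\partial_u)$, where
$$\pi:=D(p_1,\dots,p_n)\in S(V).$$
Thus $\pi(\partial_u)\in\mathfrak a$.

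*Step 2: the choice of $p$.* Choose a unit vector $v\in Y$ with $D(v)\neq0$. Take the basis of $V$ to be orthonormal with $v_1=v$, and let $\eta\in V^*$ be the first coordinate. We view elements of $S(V)$ as functions on $V^*$. For the invariant $p:=\sum_{w\in W}(wv)^m$ we have
$$\frac1m\sum_jp_j(\eta)\,v_j=\sum_{w\in W}\eta(wv)^{m-1}\,wv. \tag{3.3}$$
Let $m$ tend to infinity through multiples of $\#W$. If $wv=\zeta v$, then $\zeta^m=1$ and the summand equals $v$. Otherwise $|\eta(wv)|<1$ and the summand tends to $0$. So (3.3) tends to a positive multiple of $v$. Since $D(v)\neq0$, we can fix $m$ such that $\pi(\eta)\neq0$.

*Step 3: surjectivity.* The polynomial $\pi$ is homogeneous, say of degree $K$, and $\pi(\eta)$ is its coefficient of $v_1^K$. Since $v_1\in Y$, Lemma 3.5(a) with both flats equal to $Y$ shows that $M_Y$ is stable under the integration operator $I:u_1^k\mapsto u_1^{k+1}/(k+1)$. On $M_Y$ we have
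$$\pi(\partial_u)\,I^K=\pi(\eta)+N,$$
where $N$ strictly lowers the degree in $u_2,\dots,u_n$. So $N$ is locally nilpotent and $\pi(\eta)+N$ is invertible on $M_Y$. Therefore $M_Y=\pi(\partial_u)M_Y\subseteq M_0$. ∎

### 3.4. The decomposition by flats

The next argument is modeled on the decomposition of rational functions according to their poles [BV], and on Efimov's proof that the cohomological Hall algebra of a symmetric quiver is free [Efi].

**Proposition 3.9.** *The graded $W$-module $M_0$ has a finite filtration whose successive quotients are the modules $P_X$, one for each flat $X$.*

*Proof.* List the flats as $X_1=V,\dots,X_r=0$ in order of weakly decreasing dimension. Put $N_i:=M_{X_1}+\dots+M_{X_i}$ and $N_0:=0$. By Proposition 3.8, $N_r=M_0$. Fix $i$, and write $X:=X_i$ and $M_X^+:=\sum_{Y\supsetneq X}M_Y$. We have
$$N_i/N_{i-1}\cong M_X/(M_X\cap N_{i-1})\qquad\text{and}\qquad M_X^+\subseteq M_X\cap N_{i-1}.$$
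It remains to show that the last inclusion is an equality. Put $D:=D_{0,X}$.

Let $Y=X_j$ with $j<i$, so that $Y\not\subseteq X$. Let $Z$ be the intersection of the reflecting hyperplanes that contain both $X$ and $Y$. Then $Z\supseteq Y$ and $Z\supsetneq X$. A reflecting hyperplane that contains $Y$ but not $Z$ cannot contain $X$, so $D_{Y,Z}$ divides $D$. By Lemma 3.5(b),
$$D(y)M_Y\subseteq M_Z\subseteq M_X^+.$$
Hence $D(y)$ annihilates the image of $M_X\cap N_{i-1}$ in $P_X$.

On the other hand, Lemma 3.5(a) gives
$$P_X=\operatorname{Ind}_{W_X}^W\bigl(P_0^X\bigr)\otimes\mathbb C[y_X,u_X]. \tag{3.4}$$
Regard $D(y)$ as a polynomial in $y_X$. Its part of top degree is the restriction $D|_X$, which is nonzero and has scalar coefficients. Comparing parts of top degree in $y_X$ shows that $D(y)$ acts injectively on (3.4). So the image of $M_X\cap N_{i-1}$ in $P_X$ is zero. ∎

### 3.5. The character of the Hurwitz module

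*Proof of Theorem 1.2.* Put $\kappa(g):=(1-q^{-1})^n\det(1-q^{-1}g)$, and suppress the argument $\log q$. We prove by induction on the rank that
$$\kappa(g)\operatorname{ch}_gP_0=\#W\cdot\mathcal F^{\mathrm{conn}}_W(g). \tag{3.5}$$
In rank $0$ both sides equal $1$.

Let $X\neq0$ be a flat. The polynomial factor in (3.4) has character $(1-q^{-1})^{-2\dim X}$. For an element of $W_X$, the values of $\kappa$ computed on $V$ and on $X^\perp$ differ by the factor $(1-q^{-1})^{2\dim X}$. The induction hypothesis and the formula for an induced character therefore give
$$\kappa(g)\operatorname{ch}_gP_X=\sum_{w\in W}\mathcal F^{\mathrm{conn}}_{W_X}(w^{-1}gw).$$
Sum over $X\ne0$ and use (2.2). Since $\mathcal F_W$ and $\mathcal F_W^{\mathrm{conn}}$ are class functions, we get
$$\kappa(g)\sum_{X\ne0}\operatorname{ch}_gP_X=\#W\cdot\bigl(\mathcal F_W(g)-\mathcal F_W^{\mathrm{conn}}(g)\bigr).$$
By Proposition 3.9 and (3.2), the same sum over all flats equals $\#W\cdot\mathcal F_W(g)$. Subtracting proves (3.5).

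By Lemma 2.1, the Laurent polynomial $\mathcal F^{\mathrm{conn}}_W(\mathrm{id})$ is divisible by $\kappa(\mathrm{id})=(1-q^{-1})^{2n}$. So the Hilbert series of $P_0$ is a Laurent polynomial, and $P_0$ is finite-dimensional. Finally,
$$\sum_i\operatorname{tr}(g\mid\mathcal H^i_W)\,q^i=q^{-n}\operatorname{ch}_gP_0,$$
which turns (3.5) into (1.1). ∎

*Proof of Corollary 1.3.* Let $W'$ have rank $n$. By Theorem 1.2, the graded trace of $g$ on $\operatorname{Ind}_{W'}^W\mathcal H_{W'}$ is
$$\frac{q^n}{(q-1)^n\det(q-g)}\sum_{w\in W}\mathcal F^{\mathrm{conn}}_{W'}(w^{-1}gw).$$
Inverting the second identity of (2.2) gives $\sum_{W'}\mu(W',W)\mathcal F^{\mathrm{conn}}_{W'}=\mathcal F^{\mathrm{full}}_W$. This is a class function, and the claim follows. ∎

### 3.6. Real reflection groups

*Proof of Theorem 1.4.* Choose the basis $v_j$ orthonormal in the real form of $V$. Multiplication by $\frac12\sum_j(x_j^2-y_j^2)$ preserves $Q_X\otimes\mathbb C[V]$, because $\sum_jx_j^2$ is invariant. The leading term of this function is $\sum_jy_ju_j$. Using also Proposition 3.7 with $p=\frac12\sum_jv_j^2$, we see that every $M_X$ is stable under
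$$E:=\sum_jy_ju_j\qquad\text{and}\qquad F:=-\sum_j\partial_{y_j}\partial_{u_j}.$$
Both operators commute with $W$. They have degrees $2$ and $-2$, and
$$[E,F]=n+\sum_j\bigl(y_j\partial_{y_j}+u_j\partial_{u_j}\bigr).$$
So they define an action of $\mathfrak{sl}_2$ on $P_0$, in which the part of degree $-n-i$ has weight $-i$. In the dual representation, $\mathcal H_W^i$ has weight $i$.

The spaces $M_X$ are graded by the degrees in $y$ and in $u$ separately. Let $\mathcal H_W^{a,b}$ be dual to the part of $P_0$ of degree $-n-a$ in $y$ and degree $b$ in $u$. It has weight $a-b$, and it vanishes for $b<0$. The operators $E$ and $F$ preserve $a+b$. The weights of a finite-dimensional $\mathfrak{sl}_2$-module are symmetric, so $\mathcal H_W^{a,b}\cong\mathcal H_W^{b,a}$ as $W$-modules. In particular, $\mathcal H_W^{a,b}$ also vanishes for $a<0$. ∎

### 3.7. Full factorizations in Weyl groups

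*Proof of Theorem 1.5.* A full factorization in a direct product is a shuffle of full factorizations in the factors. So $\Psi_W$ is multiplicative, and we may assume that $W$ is irreducible. The five exceptional types are checked in [DLM3, §4.4]. It remains to prove the three tree formulas. Put $Z:=q-2+q^{-1}$, so that $q^d-2+q^{-d}=Z[d]^2$.

*Type $A$.* Let $G(s):=\sum_{d\ge1}\mathcal F^{\mathrm{full}}_{\mathfrak S_d}(\mathrm{id};z)\,e^{ds}/d!$. The Toda equation, conjectured by Pandharipande [Pan] and proved by Okounkov [Oko] (see also [DYZ]), states that
$$e^{-s}G''(s)=\exp\bigl(G(s+z)+G(s-z)-2G(s)\bigr).$$
Substituting $\mathcal F^{\mathrm{full}}_{\mathfrak S_d}(\mathrm{id};z)=Z^{d-1}\Psi_{\mathfrak S_d}/d!$ and $x=Ze^s$ gives
$$\sum_{d\ge0}\Psi_{\mathfrak S_{d+1}}\frac{x^d}{d!^2}=\exp\Bigl(\sum_{d\ge1}[d]^2\,\Psi_{\mathfrak S_d}\frac{x^d}{d!^2}\Bigr). \tag{3.6}$$
This recursion determines all the $\Psi_{\mathfrak S_d}$.

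Deleting the root of a tree in $\mathcal T_{d+1}$ leaves an unordered forest of doubly increasing trees. The two sets of $d$ remaining labels are distributed independently among its components. The root of a component of size $k$ contributes the weight $[k]^2$. By the exponential formula, the sums $\sum_T\prod_{v\geq 2}[h_v]^2$ also satisfy (3.6). This proves the first formula.

*Types $B$ and $D$.* In our normalization, the reductions to $\mathfrak S_n$ in [DLM3, §4.4] read
$$\Psi_{B_n}(q)=[n]^2\,[2]^{2n-2}\,\Psi_{\mathfrak S_n}(q^2),\qquad Z\cdot\Psi_{D_n}(q)=[2]^{2n-2}\,\Psi_{\mathfrak S_n}(q^2)-4^{n-1}\Psi_{\mathfrak S_n}(q).$$
Replacing $q$ by $q^2$ in $[h]$ and multiplying by $[2]$ gives $[2h]$. This proves the formula for $B_n$, and it shows that
$$Z\cdot\Psi_{D_n}=\sum_{T\in\mathcal T_n}\Bigl(\prod_{v=2}^n[2h_v]^2-\prod_{v=2}^n4[h_v]^2\Bigr).$$
Telescope the difference of the two products, one vertex at a time. The identity
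$$[2h]^2-4[h]^2=[h]^2(q^h-2+q^{-h})=Z[h]^4$$
then gives the formula for $D_n$. ∎

## 4. Further comments

### 4.1. There is no polytope in type $E$

One might hope to extend the transportation polytope of type $A$ to all Weyl groups. For simple polytopes this is impossible.

**Proposition 4.1.** *For $W$ of type $E_6$, $E_7$ or $E_8$, the polynomial $\Phi_W(\mathrm{id};q)$ is not the $h$-polynomial of a simple polytope.*

*Proof.* Put $N:=\#\mathcal R$, and let $h=2N/n$ be the Coxeter number, equal to $12$, $18$ or $30$. Factorizations of the identity have even length, so their generating function is unchanged by $q\mapsto q^{-1}$. By (2.1) and Möbius inversion over all reflection subgroups,
$$(1-q)^{2n}\,\Phi_W(\mathrm{id};q)=\sum_{W'}\mu(W',W)\,[W:W']\sum_{\chi\in\operatorname{Irr}(W')}\chi(1)^2q^{N-c(\chi)}.$$

The largest proper root subsystems in the three cases have types $D_5$, $E_6$ and $E_7\times A_1$. So for $W'\ne W$ the exponents are at least $16$, $27$ and $56$, respectively, and exceed $h$.

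For $W'=W$, let $\chi$ be nontrivial, and let $a$ be the multiplicity of the eigenvalue $-1$ of a reflection in $\chi$. The $n$ simple reflections have no common fixed vector in this representation, so $na\ge\chi(1)$. Hence $N-c(\chi)=2Na/\chi(1)\ge h$, with equality for the reflection representation.

It follows that $(1-q)^{2n}\Phi_W(\mathrm{id};q)=1+bq^h+\cdots$ with $b>0$. So the coefficient of $q$ in $\Phi_W(\mathrm{id};q)$ is $2n$, and the coefficient of $q^h$ exceeds $\binom{2n+h-1}{h}$. This violates McMullen's upper bound inequality [McM]. ∎

### 4.2. Full and connected factorizations

For the cyclic group of order $6$, Example 3.3 shows that the virtual module in Corollary 1.3 has graded dimension
$$(q^4+2q^3+3q^2+4q+5)-2(q+2)-3=q^4+2q^3+3q^2+2q-2.$$
This is the failure of positivity noted in [DLM3, §4.4]. It comes entirely from the inversion over subgroups of maximal rank. For Weyl groups, Theorem 1.5 says that the graded dimension stays nonnegative, and our proof gives no uniform reason for this.

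**Question 4.2.** For a Weyl group, is the virtual module in Corollary 1.3 always a genuine graded representation?

### 4.3. Possible geometry behind the Hurwitz module

Theorem 1.4 suggests that for Weyl groups the Hurwitz module is the cohomology of a variety, graded by weights. We have not proved this, but two candidates stand out. The first is a wild character variety; for $\mathrm{GL}_n$, the point counts of such varieties are also given by logarithms of sums over partitions [HMW]. The second comes from unramified affine Springer fibers, whose equivariant homology is related to Cherednik algebras in [BL].

**Question 4.3.** For a Weyl group $W$, is the bigraded space $\bigoplus_{a,b}\mathcal H_W^{a,b}$ the associated graded of the cohomology of a character variety, or of a natural summand of it?

For the other reflection groups the corresponding algebraic groups do not exist, while Definition 3.2 applies unchanged.
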